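\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[margin=1.08in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\iu}{\mathrm i}
\newcommand{\sA}{\mathsf A}

\title[The LP bound up to a polynomial factor]
{The linear programming bound for $q$-ary codes up to a polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

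\begin{abstract}
Salmon showed that Delsarte's linear program for binary codes has rate $1/2$
at relative distance $1/2-1/\pi$, and he went on to compute its rate at every
relative distance. We determine the optimum of the program up to a polynomial
factor, over every alphabet and at every rate. The largest minimum distance
that it allows for $q$-ary codes of length $n$ and rate $R$ is
\[
 \delta_q(R)\,n+\alpha_1\bigl(\beta_q(R)\,n\bigr)^{1/3}+O(\log n).
\]
Here $-\alpha_1$ is the first zero of the Airy function, and
$\delta_q,\beta_q$ are read off from an obstacle problem on two circles.
For binary codes of rate $1/2$ the second term is $\alpha_1(2n/3\pi)^{1/3}$,
and both Krawtchouk sign-uncertainty radii have the same expansion.
For $q\ge3$ the leading term is new as well. The ternary and quaternary
half-rate distances are $4/9-1/(\sqrt3\,\pi)$ and $1-\log2$.

The lower bound rests on a quadrature formula at the Airy zeros. The upper
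bound uses the same obstacle problem as the lower bound, together with
polarization and H\"ormander's $\bar\partial$-estimate.
\end{abstract}

\maketitle
\begingroup
\small
\tableofcontents
\endgroup

\section{Introduction}

Fix an integer $q\ge2$, put $Q=q-1$, and define the Krawtchouk polynomials by
\begin{equation}
 \sum_{j=0}^nK_j^{(n)}(i)z^j=(1+Qz)^{n-i}(1-z)^i.
 \label{eq:K}
\end{equation}
By Delsarte's theorem~\cite{Del73}, a $q$-ary code of length $n$ and minimum
distance $d$ has size at most
\begin{equation}
 \LP_n(d)=\max\left\{\sum_{i=0}^nA_i:
 \begin{array}{l}
 A_0=1,\quad A_i\ge0,\quad A_i=0\quad(1\le i<d),\\[2pt]
 \sum_iA_iK_j^{(n)}(i)\ge0\quad(0\le j\le n)
 \end{array}\right\}.
 \label{eq:LP}
\end{equation}
For $0<R<1$, the largest distance that this bound allows at rate $R$ is
\[
 d_q(n,R)=\max\{d:\LP_n(d)\ge q^{Rn}\}.
\]
Salmon~\cite{Sal26a} proved that $d_2(n,\frac12)=(\frac12-\frac1\pi)n+o(n)$,
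and in~\cite{Sal26b} he found the limit of $d_2(n,R)/n$ for every $R$. We treat
all alphabets and reduce the error from $o(n)$ to $O(\log n)$.

The answer involves two constants. Let $U_R$ be the supremum of the subharmonic
functions on $\CC$ that lie below both
\begin{equation}
 \psi_0(z)=\log\max(1,|z|)
 \quad\text{and}\quad
 \psi_1(z)=(R-1)\log q+\log\max(|1+Qz|,|1-z|).
 \label{eq:obstacles}
\end{equation}
Proposition~\ref{prop:edge} shows that there are positive numbers $\delta_q(R)$
and $\beta_q(R)$ with
\begin{equation}
 U_R(e^{-p})=-\delta_q(R)\,p+\frac{\beta_q(R)}{12}\,p^3+O(p^5)
 \qquad(p\downarrow0).
 \label{eq:constants}
\end{equation}
Let $-\alpha_1>-\alpha_2>\cdots$ be the zeros of the Airy function $\Ai$, so
that $\alpha_1=2.33810\ldots$.

\begin{theorem}[two-term linear programming bound]
\label{thm:main}
For every $q\ge2$ and $0<R<1$,
\begin{equation}
 \boxed{d_q(n,R)=\delta_q(R)\,n+\alpha_1\bigl(\beta_q(R)\,n\bigr)^{1/3}
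 +O(\log n).}
 \label{eq:main}
\end{equation}
Moreover, $\LP_n(d)=q^{Rn}n^{O(1)}$ whenever $d=d_q(n,R)+O(\log n)$.
\end{theorem}

\begin{corollary}[the Delsarte rate]
\label{cor:rate}
The function $\delta_q$ is a convex decreasing bijection from $(0,1)$ to
$(0,1-1/q)$. For $0<\delta<1-1/q$,
\[
 \lim_{n\to\infty}\frac1n\log_q\LP_n(\lceil\delta n\rceil)=\delta_q^{-1}(\delta).
\]
In particular, $q$-ary codes of relative distance $\delta$ have asymptotic rate
at most $\delta_q^{-1}(\delta)$.
\end{corollary}

Section~\ref{sec:constants} evaluates both constants at $R=1/2$ for every $q$.
The first three cases are as follows.
\begin{center}
\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{@{}llll@{}}
\toprule
$q$ & $\delta_q(1/2)$ & $\beta_q(1/2)$ & coefficient of $n^{1/3}$\\
\midrule
$2$ & $\frac12-\frac1\pi=0.18169\ldots$ & $\frac2{3\pi}$ & $1.394\ldots$\\
$3$ & $\frac49-\frac1{\sqrt3\,\pi}=0.26066\ldots$
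    & $\frac8{81}+\frac2{3\sqrt3\,\pi}$ & $1.414\ldots$\\
$4$ & $1-\log2=0.30685\ldots$ & $\frac34\zeta(3)-\log2$ & $1.386\ldots$\\
\bottomrule
\end{tabular}
\end{center}
That section also gives the binary constant $\beta_2$ at every rate. For
$q\ge5$ it shows that $\delta_q$ and $\beta_q$ are explicit affine functions of
$R$ on an interval about $1/2$, and that this interval exhausts $(0,1)$ as
$q\to\infty$.

The same argument sharpens the sign uncertainty theorem of~\cite{Sal26a}. Take
$q=2$, and let $A^{\mathrm K}_\pm(n)$ be the least $r$ for which some nonzero
real vector $u$ satisfies $2^{-n/2}\sum_iK^{(n)}_i(k)u_i=\pm u_k$ for all $k$,
has $u_0=0$, and has $u_i\ge0$ for $i\ge r$.

\begin{theorem}[two-term sign uncertainty]
\label{thm:sign}
For both signs,
\[
 A^{\mathrm K}_\pm(n)=\Bigl(\frac12-\frac1\pi\Bigr)n
 +\alpha_1\Bigl(\frac{2n}{3\pi}\Bigr)^{1/3}+O(\log n).
\]
\end{theorem}

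For binary codes, the classical upper bounds on the Delsarte rate are those of
McEliece, Rodemich, Rumsey, and Welch~\cite{MRRW77}. They were improved in 2026
by OpenAI~\cite[Chapter~2]{OAI26}, Alrabiah and Guruswami~\cite{AG26}, and Gay,
Jeronimo, and Liu~\cite{GJL26}. Lower bounds on the optimum go back to
Samorodnitsky~\cite{Sam01} and Navon and Samorodnitsky~\cite{NS05}. Salmon's two
papers closed the gap, following the determination of the Cohn--Elkies exponent
in~\cite[Chapter~1]{OAI26}. The results with matching upper and lower bounds
compare as follows.
\begin{center}
\small
\renewcommand{\arraystretch}{1.12}
\begin{tabular}{@{}llll@{}}
\toprule
 & alphabet & rate & error in $d_q(n,R)$\\
\midrule
Salmon~\cite{Sal26a} & $q=2$ & $R=1/2$ & $o(n)$\\
Salmon~\cite{Sal26b} & $q=2$ & all $R$ & $o(n)$\\
this paper & all $q$ & all $R$ & $O(\log n)$\\
\bottomrule
\end{tabular}
\end{center}
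For $q\ge3$, upper bounds on the rate of codes were given by
Aaltonen~\cite{Aal90} and by Ben-Haim and Litsyn~\cite{BHL07}, and recently
through quantum channels in~\cite{AG26} and by Akhiiarov, Boyvalenkov,
Cherkashin, and Raigorodskii~\cite{ABCR26}. We know of no earlier determination
of the nonbinary Delsarte rate at any $\delta\in(0,1-1/q)$. We do not decide
whether it equals the limit of the channel bounds, as it does for
$q=2$~\cite{Sal26b}, or whether codes can attain it.

The binary obstacle problem is Salmon's~\cite{Sal26b}. So is the starting point
of our lower bound: a normalized dual solution has a generating polynomial
bounded by $e^{nU_R}$, and half of its mass lies below the minimum distance.
To reach the second term we pass to an Airy coordinate near weight
$\delta_q(R)n$ and apply a quadrature formula there. That formula, and the
extremal function $\Ai(Z)^2/(Z+\alpha_1)$, are modeled on Levenshtein's use of
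Gauss quadrature and Christoffel--Darboux kernels~\cite{Lev95}.

The upper bounds in~\cite{Sal26a,Sal26b} come from a construction on $N$ qubits.
We argue instead from the obstacle problem. The key fact is that
$U_R(z)\le U_R(|z|)$, both before and after the MacWilliams transform. Bergweiler
and Eremenko~\cite{BE14} showed that this inequality characterizes limits of
polynomials with positive coefficients, and we need a quantitative statement of
that kind in two bases at once. We write down polynomials with nonnegative
coefficients that obey the bound $e^{nU_R}$ near one point. We then correct them
to obey it everywhere, by the method of peak sections~\cite{Tia90}. Testing a
feasible solution of~\eqref{eq:LP} against two of these polynomials bounds its
objective.

Throughout, $q$ and $R$ are fixed, $n$ is large, and logarithms are natural. We
abbreviate $U=U_R$, $\delta=\delta_q(R)$, $\beta=\beta_q(R)$, and
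\[
 W=(\beta n)^{1/3},\qquad d_n^*=\delta n+\alpha_1W.
\]
The positive constants $C,c$ may change from line to line. They may depend on
$q$, $R$, and small fixed parameters.

\section*{Use of generative artificial intelligence}

This paper, including its proofs, was written by an AI system. No proof depends
on a numerical computation.

\section{The two-circle obstacle problem}
\label{sec:obstacle}

\subsection{Preliminaries on the program}

Put $v_i=\binom niQ^i$, so that $v_iK^{(n)}_j(i)=v_jK^{(n)}_i(j)$. By duality,
$\LP_n(d)$ is the minimum of $f(0)$ over
\begin{equation}
 f=\sum_jb_jK_j^{(n)},\qquad b_0=1,\quad b_j\ge0,\quad f(i)\le0\quad(d\le i\le n).
 \label{eq:dual}
\end{equation}
The program respects puncturing, shortening, and parity extension. We recall the
standard argument.

\begin{lemma}
\label{lem:operations}
We have $\LP_{n+1}(d+1)\le\LP_n(d)$ and $\LP_{n+1}(d)\le q\LP_n(d)$. If $q=2$
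and $d$ is even, some optimal solution has $A_i=0$ for all odd $i$.
\end{lemma}

\begin{proof}
Summing over spheres shows that $\LP_n(d)$ is the maximum of $\sum_xa(x)$ over
nonnegative positive definite functions on $\ZZ_q^n$ that equal $1$ at the origin
and vanish on weights $1,\dots,d-1$. Summing $a$ over the last coordinate gives
the first inequality. Restricting $a$ to the subgroup where that coordinate
vanishes gives the second, by Poisson summation. For the last claim, sum over the
last coordinate, identify $\ZZ_2^{n-1}$ with the even-weight subgroup, and extend
by zero.
\end{proof}

\subsection{Symmetry and polarization}

On $\CC^2$ we use coordinates $(X,Y)$ and $(X',Y')$ related by
\begin{equation}
 (X',Y')=q^{R-1}(X+QY,\,X-Y),\qquad (X,Y)=q^{-R}(X'+QY',\,X'-Y').
 \label{eq:coordinates}
\end{equation}
Put $z=Y/X$ and $w=Y'/X'=\omega(z)$, where $\omega(z)=(1-z)/(1+Qz)$. Subharmonic
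functions $u\le\psi_0+O(1)$ correspond to logarithmically homogeneous
plurisubharmonic functions $\log|X|+u(Y/X)$. The two obstacles become
$\log\max(|X|,|Y|)$ and $\log\max(|X'|,|Y'|)$, and we write $\Psi$ for the
function corresponding to $U$. Exchanging the coordinate systems replaces $R$ by
$1-R$. Hence
\begin{equation}
 U_R(z)=U_{1-R}(\omega(z))+\log|1+Qz|+(R-1)\log q.
 \label{eq:duality}
\end{equation}

Let $\Gamma_0=\{|z|=1\}$ and $\Gamma_1=\{|w|=1\}$, and let $S_\nu$ be the set of
points of $\Gamma_\nu$ where $U=\psi_\nu$. The circle $\Gamma_1$ has equation
$2\re z+(q-2)|z|^2=0$, so it lies in the closed left half-plane. Statements about
$U$ at $z=\infty$ refer to $U-\log|z|$.

\begin{lemma}
\label{lem:regularity}
The function $\Psi$ is plurisubharmonic and locally Lipschitz on
$\CC^2\setminus\{0\}$, and $U$ is harmonic outside $S_0\cup S_1$.
\end{lemma}

\begin{proof}
We use Walsh's translation argument~\cite{Wal68}. Composition with
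$k\in SU(2)$ changes the obstacles by at most $C\|k-I\|$, so
$\Psi\circ k\le\Psi+C\|k-I\|$. Thus $\Psi$ is Lipschitz on the unit sphere. A
continuous supremum of plurisubharmonic functions is plurisubharmonic.

By the maximum principle on the two sides of $\Gamma_\nu$, a subharmonic function
$u\le\psi_0+O(1)$ lies below $\psi_\nu$ everywhere once it does so on
$\Gamma_\nu$. The Poisson modification of $U$ in a small disk about a point
outside $S_0\cup S_1$ therefore lies below both obstacles, and so equals $U$.
\end{proof}

Clearly $U(\bar z)=U(z)$. Put $V(z)=\max(U(z),U(-z))$. The next proof uses
polarization, for which see~\cite{BS00}.

\begin{lemma}[angular monotonicity]
\label{lem:monotone}
We have $V=U$ on the closed right half-plane, and $U(re^{\iu\theta})$ is
nonincreasing in $\theta\in[0,\pi/2]$. In particular, $U(z)\le U(|z|)$ for all
$z$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be an open sector in the right half-plane. Let $u\le\psi_0$ be
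continuous and subharmonic, with $u=U$ on $\partial\Sigma$. The function equal to
$\max(U,u)$ on $\Sigma$ and to $U$ elsewhere is subharmonic, lies below $\psi_0$,
and agrees with $U$ on $\Gamma_1$. It therefore lies below both obstacles, so
$u\le U$ on $\Sigma$.

Taking $\Sigma$ to be the right half-plane and $u(z)=U(-\bar z)$ proves the first
claim. Now let $0\le\theta_1<\theta_2\le\pi/2$ and
$\phi=(\theta_1+\theta_2)/2$. Take
$\Sigma=\{\phi-\pi/2<\arg z<\phi\}$ and $u(z)=V(e^{2\iu\phi}\bar z)$. On the two
boundary rays $e^{2\iu\phi}\bar z=\pm z$, so $u=V=U$ there. At
$z=re^{\iu\theta_1}$ we obtain $U(re^{\iu\theta_2})\le U(re^{\iu\theta_1})$.
\end{proof}

\subsection{The edge and its Airy coordinate}

The exterior of the unit disk is described by $U^\vee(z)=U(1/z)+\log|z|$. We say
that $U$ is \emph{flat} if $U^\vee$ vanishes on the unit disk, and we then put
$\delta^\vee=\beta^\vee=0$.

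\begin{proposition}
\label{prop:edge}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item The function $U$ vanishes on an arc of $\Gamma_0$ about $1$, and
$U(0)=(R-1)\log q$.
\item For $\re p>0$ and $|\im p|<\pi/2$ we have $U(e^{-p})=\re g(p)$, where $g$
is holomorphic, real on $(0,\infty)$, and satisfies $g''>0$ there. Near $0$ it
extends to an odd function $g(p)=-\delta p+\beta p^3/12+O(p^5)$ with
$\delta,\beta>0$.
\item If $U$ is not flat, then \textup{(b)} holds for $U^\vee$, with constants
$\delta^\vee,\beta^\vee$. In all cases $\delta<1-\delta^\vee$ and $\delta<Q/q$.
\item If $U$ is not flat, there is a holomorphic function $h$ near $0$, with real
coefficients and $h'(0)>0$, such that $\re h\le U^\vee$, with equality on the
positive axis.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Suppose that $S_0\subset\{\pm1\}$. Isolated points are removable, so $U$ is
harmonic off $S_1$. The set $S_1$ is nonempty, since otherwise $U-\psi_1$ would be
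a nonconstant superharmonic function on the sphere. Now $U-\psi_1$ is
superharmonic off $S_1$ and zero on $S_1$, hence nonnegative. This gives
$U(1)\ge R\log q>0$, which is false. Thus $S_0$ contains a nonreal point, and by
Lemma~\ref{lem:monotone} it contains an arc about $1$. The value $U(0)$ follows
from~\eqref{eq:duality}.

(b) The function $U$ is harmonic in the right half-disk, which defines $g$.
Schwarz reflection and (a) give the odd extension. By Lemma~\ref{lem:monotone},
$\im g'\ge0$ in the upper half of the half-strip. If $\im g'$ vanished
identically, then $g$ would be linear with bounded real part, hence zero. This
contradicts $U(0)<0$. So $\im g'>0$ there, and Hopf's lemma gives $g''>0$ on
$(0,\infty)$. The leading term $ap^{2k}$ of $g'(p)-g'(0)$ must have nonnegative
imaginary part throughout the first quadrant. This forces $k=1$ and $a>0$, so
$\beta>0$. Finally, $\delta>0$ because $g$ is convex on $[0,\infty)$ with
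$g(0)=0>g(\infty)$. For small $p=\sigma+\iu\theta$ we record the consequence
\begin{equation}
 \re g(p)=\sigma\Bigl(-\delta+\frac\beta{12}(\sigma^2-3\theta^2)+O(|p|^4)\Bigr).
 \label{eq:Reg}
\end{equation}

(c) If $U$ is not flat, the maximum principle gives $U^\vee(0)<0$, and the proof
of (b) applies. Since $U$ is subharmonic, its radial derivative cannot jump down
across $\Gamma_0$. At $e^{\iu\theta}$ this says
\[
 \delta+\beta\theta^2/4\le1-\delta^\vee-\beta^\vee\theta^2/4+O(\theta^4),
\]
so $\delta<1-\delta^\vee$. Next, use~\eqref{eq:duality} to expand
$U_{1-R}(-t)\le U_{1-R}(t)$ as $t\downarrow0$. The result is
$q(1-\delta^\vee)-Q\le Q-q\delta$, and hence $\delta<Q/q$.

(d) If $q=2$, then $U^\vee=U$ by symmetry. By (c) and~\eqref{eq:Reg}, we have
$\re g(p)\le U(e^{-p})$ in a full neighborhood of $p=0$. Apply this at rate $1-R$
and substitute in~\eqref{eq:duality}. This gives $h$, with
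$h'(0)=1-2\delta_2(1-R)>0$.

If $q\ge3$, then $U^\vee$ is harmonic near $0$, say $U^\vee=\re h$. On the right
half-plane, $u(z)=U(z)-U(-\bar z)$ is nonnegative, and it is superharmonic off
$S_0$. In particular $h'(0)\ge0$. Suppose that $h'(0)=0$. Hopf's lemma gives
$u=0$ near infinity, and the minimum principle gives $u=0$ for $|z|\ge1$. By (c)
at rate $1-R$, the function $U$ is not harmonic at the points of $\Gamma_1$ near
$0$. Apart from $0$ these lie in the open left half-disk, so $u>0$ in the right
half-disk. Hopf's lemma now gives $u\ge c(1-|z|)$ near each point of the open
right semicircle, so $u$ is not superharmonic there. That semicircle therefore
lies in $S_0$. Since $u=0$ for $|z|\ge1$, it follows that $U$ vanishes on all of
$\Gamma_0$ and is harmonic outside it. Thus $U$ is flat.
\end{proof}

For complex $y$ near $\delta$, let $s=s(y)$ be the small solution of $g'(s)=-y$
with $\re s\ge0$, and put
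\begin{equation}
 E(y)=g(s)+sy.
 \label{eq:Legendre}
\end{equation}
For real $y>\delta$ there are two choices of $s$, and both give $\re E=0$. The
function $g''$ is odd and real with $g'''(0)>0$, so $\re g''(p)\ge0$ for small $p$
with $\re p\ge0$. Also $E'=s$ and $E''=-1/g''(s)$. In these regions, therefore,
\begin{equation}
 \text{$\re g$ is concave on vertical lines and $\re E$ is concave on
 horizontal lines.}
 \label{eq:concave}
\end{equation}

As functions of $s$, the quantity $E=-\beta s^3/6+\cdots$ is odd and
$\delta-y=\beta s^2/4+\cdots$ is even. Hence $E=-\frac43\zeta(y)^{3/2}$ with the
principal branch, where $\zeta(y)=\beta^{-1/3}(\delta-y)+\cdots$ is holomorphic
and has real coefficients. The \emph{Airy coordinate} of a weight $x$ is
$Z=n^{2/3}\zeta(x/n)$. Its inverse is holomorphic for $|Z|\le cn^{2/3}$, and
\begin{equation}
 x(Z)=\delta n-WZ+O(n^{-1/3}|Z|^2),\qquad x'(Z)=-W+O(n^{-1/3}|Z|).
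 \label{eq:xZ}
\end{equation}
In particular $x(-\alpha_1)=d_n^*+o(1)$. With the notation
$\sA(Z)=|\exp(-\frac43Z^{3/2})|$, we have
\begin{equation}
 e^{n\re E(x(Z)/n)}=\sA(Z).
 \label{eq:EA}
\end{equation}

\section{The Airy uncertainty principle}
\label{sec:lower}

\subsection{Quadrature at the Airy zeros}

Call a large number $T$ \emph{admissible} if
$\frac23T^{3/2}\in\frac\pi4+\pi\ZZ$. The classical expansions of
$\Ai$~\cite[\S9.7]{DLMF} give
\begin{equation}
 |\Ai(Z)|^2+\frac{|\Ai'(Z)|^2}{1+|Z|}\asymp\frac{\sA(Z)}{(1+|Z|)^{1/2}}
 \qquad(Z\in\CC).
 \label{eq:Airy}
\end{equation}
They also show that $|\Ai(Z)|^2$ alone has this order for $Z\ge0$ and on circles
of admissible radius. There are $O(T^{3/2})$ zeros with $\alpha_k<T$, and
$\Ai'(-\alpha_k)^2\asymp\alpha_k^{1/2}$.

\begin{lemma}[quadrature and interpolation]
\label{lem:quadrature}
Let $T$ be admissible. Let $\phi$ be holomorphic on $|Z|\le T$, with
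$|\phi|\le\eta\sA$ on $|Z|=T$. Then
\begin{align}
 \int_{-T}^T\phi(Z)\,dZ
 &=\sum_{\alpha_k<T}\frac{\phi(-\alpha_k)}{\Ai'(-\alpha_k)^2}+O(T\eta),
 \label{eq:quadrature}\\
 \max_{[-T/2,T/2]}|\phi|
 &\le T^C\Bigl(\eta+\max_{\alpha_k<T}
 \bigl(|\phi(-\alpha_k)|+|\phi'(-\alpha_k)|\bigr)\Bigr).
 \label{eq:interpolation}
\end{align}
\end{lemma}

\begin{proof}
The Wronskian of $\Ai$ and $\Bi$ is $1/\pi$, so $\Bi/\Ai$ has residue
$-1/(\pi\Ai'(-\alpha_k)^2)$ at $-\alpha_k$. The integral of $\phi\Bi/\Ai$ around
$|Z|=T$ is thus $-2\iu$ times the sum in~\eqref{eq:quadrature}. The identity
$\Ai(Z)\pm\iu\Bi(Z)=2e^{\pm\pi\iu/3}\Ai(Ze^{\mp2\pi\iu/3})$
\cite[\S9.2]{DLMF} gives
\[
 \Bi/\Ai=\pm\iu+O(1/\sA)\qquad(|Z|=T,\ \pm\im Z\ge0).
\]
In the terms $\pm\iu\phi$, move each semicircle to the real axis. The same integral
is then $-2\iu\int_{-T}^T\phi+O(T\eta)$.

Since $\Ai''(-\alpha_k)=0$, Cauchy's formula for $\phi/\Ai^2$ reads
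\[
 \frac{\phi(Z)}{\Ai(Z)^2}
 =\sum_{\alpha_k<T}\frac{\phi(-\alpha_k)+\phi'(-\alpha_k)(Z+\alpha_k)}
 {\Ai'(-\alpha_k)^2(Z+\alpha_k)^2}
 +\frac1{2\pi\iu}\oint_{|t|=T}\frac{\phi(t)\,dt}{\Ai(t)^2(t-Z)}.
\]
On $[-T,T]$ we have $|\Ai(Z)|\le C\min(1,T^{1/4}|Z+\alpha_k|)$, and
\eqref{eq:interpolation} follows.
\end{proof}

Taking $\phi=\Ai^2/(Z+\alpha_1)$ and $\eta=CT^{-3/2}$, and letting $T\to\infty$,
we obtain
\begin{equation}
 \int_\RR\frac{\Ai(Z)^2}{Z+\alpha_1}\,dZ=0.
 \label{eq:zero-mean}
\end{equation}

\subsection{The last sign change}

\begin{theorem}[Airy uncertainty principle]
\label{thm:uncertainty}
Let $F(z)=\sum_{i=0}^nc_iz^i$ be a real polynomial with
\[
 |F|\le e^{nU},\qquad\sum_i|c_i|=1,\qquad\sum_ic_i\ge0,\qquad
 c_i\le0\quad(i\ge d).
\]
Then $d\ge d_n^*-O(\log n)$, with a constant depending only on $q$ and $R$.
\end{theorem}

\begin{proof}
Put $\eta=n^{-B}$, $\ell_0=5(B+1)\log n$, and $\ell=\lceil B'\ell_0\rceil$, where
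$B$ and $B'$ are large constants. The constants $C,c$ below do not depend on them.
Suppose that $d\le d_n^*-2\ell-2$. We show that $\sum_{i<d}|c_i|=o(1)$. This is a
contradiction, because the positive coefficients have sum at least $1/2$ and all
have index below $d$.

\emph{Smoothing.}
Let $b$ be the density of a sum of $\ell$ independent uniform variables on
$[0,2]$. Its Laplace transform is $\hat b(p)=\bigl((1-e^{-2p})/(2p)\bigr)^\ell$.
For $\nu\in\{0,1\}$, put
\[
 F_\nu(z)=\sum_{i\equiv\nu\ (2)}c_iz^i,\qquad
 f_\nu(x)=\sum_{i\equiv\nu\ (2)}c_i\,b(x-i).
\]
Then $f_\nu(x)\le0$ for $x\ge d_n^*-2$. Also $|F_\nu|\le e^{nV}$, so
$|F_\nu(e^{-p})|\le e^{n\re g(p)}$ for small $p$ with $\re p\ge0$.

Fix a small $\rho>0$, and then fix $\epsilon>0$ much smaller than $\rho^2$. Define
the real entire function
\[
 \varphi_\nu(x)=\frac1{2\pi\iu}\int_{\rho/2-\iu\rho}^{\rho/2+\iu\rho}
 F_\nu(e^{-p})\,\hat b(p)\,e^{px}\,dp.
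\]
Consider the two segments $p=\sigma\pm\iu\rho$, $0\le\sigma\le\rho/2$. If
$\re y\le\delta+\epsilon$, then $\re(g(p)+py)$ decreases in $\sigma$ on them,
because $\re g'(p)=-\delta+\beta(\sigma^2-\rho^2)/4+O(\rho^4)$. By Fourier
inversion, $f_\nu$ is the same integral taken over $\iu\RR$. Thus
$f_\nu-\varphi_\nu$ is an integral over the two segments and the part
$|\im p|\ge\rho$ of $\iu\RR$. For real $x\le(\delta+\epsilon)n$ we have
$|F_\nu(e^{-p})e^{px}|\le1$ on these paths, so
\begin{equation}
 |f_\nu(x)-\varphi_\nu(x)|\le Ce^{-c\ell}.
 \label{eq:f-phi}
\end{equation}

For complex $y$ with $|y-\delta|\le\epsilon$, move the path to the line
$\re p=\re s(y)$, and join it to the endpoints along the two segments.
By~\eqref{eq:concave} and the monotonicity just noted, $\re(g(p)+py)\le\re E(y)$
on the new path. Since $|\hat b(p)|\le\hat b(\re p)$, we get
\begin{equation}
 |\varphi_\nu(ny)|\le C\exp\bigl(n\re E(y)-c\ell\re s(y)\bigr).
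 \label{eq:phi-growth}
\end{equation}

\emph{The cutoff.}
Choose an admissible $T\asymp n^{2/3}$ such that $|x(Z)/n-\delta|\le\epsilon$ for
$|Z|\le2T$. Put
\[
 \chi(Z)=\sqrt{\frac{\ell_0}\pi}\int_{-\infty}^{Z/T+1/2}e^{-\ell_0t^2}\,dt,
 \qquad
 \phi_\nu(Z)=-x'(Z)\,\chi(Z)\,\varphi_\nu(x(Z)).
\]
On the real axis $0<\chi<1$, and $1-\chi\le e^{-\ell_0/5}$ for $Z\ge-3$.
Integrating horizontally gives
\[
 |\chi(Z)|\le e^{\ell_0(\im Z/T)^2}\chi(\re Z).
\]
On the arc of $|Z|=T$ where $\re Z\le-0.99T$, this is at most $e^{-\ell_0/5}$. On
the rest of the circle it is at most $e^{\ell_0}$, and there $\re s\ge c$. For
large $B'$, Equations~\eqref{eq:EA} and~\eqref{eq:phi-growth} therefore give
$|\phi_\nu|\le\eta\sA$ on $|Z|=T$. By~\eqref{eq:f-phi} and the sign of $f_\nu$,
\begin{equation}
 \phi_\nu\le\eta\quad\text{on }[-2T,\,-\alpha_1+1/W].
 \label{eq:phi-sign}
\end{equation}

\emph{Quadrature.}
We have $\int_\RR(f_0+f_1)=\sum_ic_i\ge0$. Restrict this integral to
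$[x(T),x(-T)]$ and insert the weight $\chi$. To the right of $d_n^*$ this can only
increase it. Between $x(T)$ and $d_n^*$ it changes by at most $e^{-\ell_0/5}$. For
$x\le x(T/2)$ the functions $f_\nu$ are exponentially small, because
$x(T/2)\le(\delta-c)n$ and $|c_i|\le e^{ng(\sigma)+\sigma i}$ for every
$\sigma>0$. With~\eqref{eq:f-phi}, this shows that
\[
 \int_{-T}^T(\phi_0+\phi_1)\,dZ\ge-C\eta.
\]
The weights in~\eqref{eq:quadrature} are positive, and~\eqref{eq:phi-sign} applies
at every node. Hence $|\phi_\nu(-\alpha_k)|\le n^C\eta$ whenever $\alpha_k<T$.

Cauchy's estimate on disks of radius $1/n$ gives $|\phi_\nu''|\le n^C$ on
$[-T-1,T]$. Apply~\eqref{eq:phi-sign} and Taylor's formula at
$-\alpha_k\pm\sqrt\eta$ to obtain $|\phi_\nu'(-\alpha_k)|\le n^C\sqrt\eta$.
By~\eqref{eq:interpolation}, $|\phi_\nu|\le n^C\sqrt\eta$ on $[-T/2,T/2]$. For
large $B$ we conclude that
\begin{equation}
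 |f_\nu(x)|\le n^{-2}\qquad(x\le d_n^*).
 \label{eq:f-small}
\end{equation}

\emph{Removing the smoothing.}
Equation~\eqref{eq:Reg} and Lemma~\ref{lem:monotone} give
\[
 nV(e^{-1/W+\iu\theta})\le-\delta n/W+C-cW^2\dist(\theta,\pi\ZZ)^2.
\]
Cauchy's formula for $(1-z^2)F(z)$ on $|z|=e^{-1/W}$ therefore yields
\[
 |c_i-c_{i-2}|\le CW^{-2}e^{(i-\delta n)/W},
\]
where $c_i=0$ for $i<0$. The translates of $b$ by $2\ZZ$ sum to $1/2$. So for
$i\equiv\nu$, the number $2f_\nu(i)$ is a weighted average of
$c_i,c_{i-2},\dots,c_{i-2\ell}$. By~\eqref{eq:f-small},
\[
 \sum_{i<d}|c_i|\le\sum_{0\le i\le d_n^*}
 \bigl(2n^{-2}+C\ell W^{-2}e^{(i-\delta n)/W}\bigr)=O(\ell/W)=o(1).\qedhere
\]
\end{proof}

\begin{corollary}[lower bound]
\label{cor:lower}
We have $d_q(n,R)\ge d_n^*-O(\log n)$.
\end{corollary}

\begin{proof}
Let $d=d_q(n,R)+1$, and choose $f$ as in~\eqref{eq:dual} with $f(0)<q^{Rn}$. Put
\[
 G(z)=\sum_iv_if(i)z^i=\sum_jv_jb_j(1+Qz)^{n-j}(1-z)^j,
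 \qquad M=\sum_iv_i|f(i)|.
\]
The first expression gives $|G|\le Me^{n\psi_0}$. Since $M\ge G(1)=q^n$ and
$\sum_jv_jb_j=f(0)$, the second gives $|G|\le Me^{n\psi_1}$. Thus
$|G|\le Me^{nU}$, and Theorem~\ref{thm:uncertainty} applies to $G/M$.
\end{proof}

\section{Construction of polynomials approaching the envelope}
\label{sec:construction}

\subsection{Local models}

By Lemma~\ref{lem:monotone}, $U(r)$ is the maximum of $U$ on $|z|=r$, so it is a
convex function of $\log r$. We call its subgradients \emph{slopes}. The slopes at
$r=1$ fill $[\delta,1-\delta^\vee]$. At any other $r$ there is a single slope, and
at $r=\infty$ we take it to be $1$. A polynomial bounded by $e^{nU}$ has $i$th
coefficient at most
\[
 \mu_i=\inf_{r>0}e^{nU(r)}r^{-i}.
\]
We now construct polynomials whose coefficients nearly attain $\mu_i$ and which
obey the bound $e^{nU}$ locally. The first tool is a standard saddle-point
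estimate.

\begin{lemma}
\label{lem:powers}
Let $h$ be holomorphic and bounded on a fixed disk about $0$, with real
coefficients and $h'(0)>0$. There are $t_0,\epsilon_0,c>0$ such that $th'(t)$
increases on $[0,t_0]$, $t_0h'(t_0)\ge\epsilon_0$, and
\[
 [u^j]\,e^{nh(u)}\ge\frac c{\sqrt{j+1}}\inf_{0<t\le t_0}e^{nh(t)}t^{-j}>0
 \qquad(0\le j\le\epsilon_0n).
\]
These constants depend only on the disk, the bound, and a lower bound for $h'(0)$.
\end{lemma}

\begin{proof}
Only the displayed inequality for $j\ge1$ needs proof. Choose $t\le t_0$ with
$nth'(t)=j$. For $|\theta|\le\pi$,
\[
 nh(te^{\iu\theta})-nh(t)-\iu j\theta=j(e^{\iu\theta}-1-\iu\theta)+O(jt\theta^2).
\]
The exponential of the main term has mean $j^je^{-j}/j!\ge1/(3\sqrt j)$ and modulus
at most $e^{-cj\theta^2}$. For small $t_0$, the error changes this mean by
$O(t/\sqrt j)$.
\end{proof}

For $p_0\ge0$, put $y_0=-g'(p_0)$. When $p_0>0$, define $E$ near $y_0$
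by~\eqref{eq:Legendre}, using the solution $s$ near $p_0$. Since $g''(p_0)>0$,
statement~\eqref{eq:concave} again holds. In both cases $\mu_i=e^{n\re E(i/n)}$
for $i/n$ near $y_0$.

\begin{lemma}[summation]
\label{lem:summation}
Let $p_0\ge0$ and let $\epsilon>0$ be small. There is a neighborhood of $e^{-p_0}$
on which
\[
 \Bigl|\sum_{|i/n-y_0|\le\epsilon}\varphi(i/n)z^i\Bigr|\le Cn\,e^{nU(z)}
\]
for every $\varphi$ that is holomorphic and bounded by $e^{n\re E}$ on
$|y-y_0|\le2\epsilon$. If $U$ is not flat, the same holds for $U^\vee$.
\end{lemma}

\begin{proof}
Write $z=e^{-p}$ with $p=\sigma+\iu\theta$, and first let $\sigma>0$. By
conjugation we may assume that $y_p=-g'(p)$ has imaginary part $v\ge0$. Put
\[
 \Xi(y)=\re\bigl(E(y)-py-g(p)\bigr).
\]
This function and its gradient vanish at $y_p$. By~\eqref{eq:concave}, $\Xi\le0$
on the line $\im y=v$.

We also have $\Xi\le0$ on the sides $\re y=y_0\pm\epsilon$, $0\le\im y\le v$, when
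$p$ is near $p_0$. Except on the right side when $p_0=0$, this follows by
continuity from the strict inequality at $p=p_0$. On that side
$v=O(\sigma|p|)$ and $\re E=O(v)$, so~\eqref{eq:Reg} gives
$\Xi=-\sigma(\epsilon+O(|p|))\le0$. Below the real axis we use
$\Xi(\bar y)\le\Xi(y)+2\pi\im y$, which holds for $\im y\ge0$.

Take the rectangle $|\re y-y_0|\le\epsilon$, $|\im y|\le v$. Move its sides by
$O(1/n)$ so that they stay at distance at least $1/(2n)$ from $\frac1n\ZZ$ and
enclose exactly the points of summation. This changes $n\Xi$ by $O(1)$. The sum
equals
\[
 n\oint\frac{\varphi(y)e^{-npy}}{e^{2\pi\iu ny}-1}\,dy.
\]
The reciprocal of the denominator is $O(1)$ above the axis and
$O(e^{-2\pi n|\im y|})$ below it. This proves the bound for $\sigma>0$.

If $\sigma\le0$, then $p_0=0$ and $|\varphi(i/n)|\le1$. The sum is at most
$Cn|z|^{(\delta+\epsilon)n}$, whereas $U(z)=(1-\delta^\vee+O(|p|^2))\log|z|$.
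Proposition~\ref{prop:edge}(c) finishes the proof.
\end{proof}

\begin{lemma}[local models]
\label{lem:models}
Every point of $(0,\infty]$ has a neighborhood $\mathcal V$ in the Riemann sphere
with the following property. For large $n$ there is a polynomial
$L(z)=\sum_{i=0}^nl_iz^i$ such that
\begin{equation}
 0\le l_i\le n^C\mu_i\quad\text{for all }i,\qquad
 |L|\le n^Ce^{nU}\quad\text{on }\mathcal V,
 \label{eq:model}
\end{equation}
and $l_i\ge n^{-C}\mu_i$ whenever $|i-ny|<1$ for a slope $y$ at a point of
$\mathcal V\cap(0,\infty]$.
\end{lemma}

\begin{proof}
At a point of $(0,1)$, apply Lemma~\ref{lem:summation} with $\varphi=e^{nE}$. If
$U$ is flat, take $L=z^n$ at every point of $(1,\infty]$. If it is not, treat the
points of $(1,\infty)$ by applying the first construction to $U^\vee$ and reversing
the order of the coefficients.

At $\infty$, when $U$ is not flat, take $h$ from Proposition~\ref{prop:edge}(d).
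Let $u^nL(1/u)$ be the Taylor polynomial of $e^{nh(u)}$ of degree
$\lfloor\epsilon_0n\rfloor$. By convexity the infimum in Lemma~\ref{lem:powers} is
$\mu_{n-j}$. That lemma and Cauchy's estimate give the two bounds on the
coefficients. The omitted tail is at most $e^{Cn}(C|u|)^{\epsilon_0n}$, which is
below $e^{nU^\vee(u)}$ for small $u$.

At $1$, let $L$ be the sum of three polynomials. The first is the sum in
Lemma~\ref{lem:summation} with $p_0=0$ and
$\varphi(y)=(\Ai^2+\Ai'^{\,2})(n^{2/3}\zeta(y))$. By~\eqref{eq:EA}
and~\eqref{eq:Airy}, $|\varphi|\le n^Ce^{n\re E}$, and
$\varphi\ge n^{-C}e^{n\re E}$ on the real axis. The second is the reversal of the
corresponding polynomial for $U^\vee$. The third is $\sum z^i$ over
$\delta+\epsilon<i/n<1-\delta^\vee-\epsilon$. For these $i$ we have $\mu_i=1$, and
\eqref{eq:Reg} and its analogue for $U^\vee$ give $|z|^i\le e^{nU(z)}$ near $1$. If
$U$ is flat, omit the second polynomial and extend the third to $i=n$.

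In each case, shrinking $\mathcal V$ ensures that the indices in the last assertion
are among those treated.
\end{proof}

The model that locates the sign change is the following one. Fix a small $\epsilon$
with $\delta+3\epsilon<Q/q$, let $Z_i$ be the Airy coordinate of $i$, and put
\[
 P(z)=\sum_{|i/n-\delta|\le\epsilon}\frac{\Ai(Z_i)^2}{(Z_i+\alpha_1)^2}\,z^i.
\]

\begin{lemma}[the Airy polynomial]
\label{lem:P}
The polynomial $P$ satisfies~\eqref{eq:model} on a neighborhood of $1$. Its $i$th
coefficient is at least $n^{-C}\mu_i$ for $\delta-\epsilon\le i/n\le\delta$.
Moreover, $P(1)\ge cW$ and
\[
 P'(1)/P(1)=d_n^*+O(\log n).
\]
\end{lemma}

\begin{proof}
Everything but the last formula follows from Lemma~\ref{lem:summation},
\eqref{eq:xZ}, and~\eqref{eq:Airy}. Put $\kappa(Z)=\Ai(Z)^2/(Z+\alpha_1)$. On the
real axis $\kappa=O((1+|Z|)^{-3/2})$ and $\kappa'=O((1+|Z|)^{-1})$. The points
$Z_i$ have spacing $\asymp1/W$, and they span an interval $I$ whose endpoints have
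size $\asymp n^{2/3}$. The total variation of $\kappa$ on $I$ is $O(\log n)$. Hence,
by~\eqref{eq:xZ} and~\eqref{eq:zero-mean},
\[
 \sum_i\kappa(Z_i)=\int_I\kappa\,|x'|\,dZ+O(\log n)
 =W\int_I\kappa\,dZ+O(\log n)=O(\log n).
\]
Since $i-d_n^*=-W(Z_i+\alpha_1)+O(n^{-1/3}Z_i^2)$, we obtain
\[
 P'(1)-d_n^*P(1)=-W\sum_i\kappa(Z_i)
 +O\Bigl(n^{-1/3}\sum_i(1+|Z_i|)^{-1/2}\Bigr)=O(W\log n).\qedhere
\]
\end{proof}

\subsection{From local to global bounds}

Put $m=\lceil B\log n\rceil$ and $N=n+m$. From now on, $\vartheta$ denotes a
quantity of the form $n^Ce^{-cm}$. The constants $C,c$ do not depend on $B$. We take
$B$ so large that $\vartheta$ is negligible against each of the finitely many
powers $n^{-C}$ that occur.

The Hermitian norm
\[
 \|(X,Y)\|^2=|X|^2+Q|Y|^2=q^{1-2R}\bigl(|X'|^2+Q|Y'|^2\bigr)
\]
is diagonal in both coordinate systems. It defines a round metric on the Riemann
sphere, whose disks we denote by $D(r,\rho)$. The circles $|w|=\text{const}$ are
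the metric circles about $z=1$. Put
\[
 \Phi=n\Psi+m\log\|\cdot\|,\qquad
 M_k=\inf_{r>0}e^{\Phi(1,r)}r^{-k}\quad(0\le k\le N).
\]
The infimum is attained at a unique $r_k\in[0,\infty]$, with $r_0=0$ and
$r_N=\infty$. Since $\Phi/N$ is Lipschitz on the unit sphere,
\begin{equation}
 k\le CNr_k,\qquad N-k\le CN/r_k.
 \label{eq:rk}
\end{equation}
Define $M'_j$ and $r'_j$ in the same way in the primed coordinates. A \emph{form}
is a homogeneous polynomial of degree $N$. We write it as
\[
 F=\sum_kc_k(F)X^{N-k}Y^k=\sum_jc'_j(F)X'^{\,N-j}Y'^{\,j}
\]
and identify it with $F(1,z)$. By Lemma~\ref{lem:monotone} at rates $R$ and $1-R$,
the bound $|F|\le e^\Phi$ on the circle $|z|=r_k$ implies $|c_k(F)|\le M_k$, and
the same bound on $|w|=r'_j$ implies $|c'_j(F)|\le M'_j$.

\begin{lemma}[patching]
\label{lem:patching}
Fix a small $\rho>0$. Let $r\in[0,\infty]$ and $\mathcal V\supset D(r,2\rho)$. Let
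$G$ be a real form with
\begin{equation}
 \begin{gathered}
 |G|\le n^Ce^\Phi\ \text{ on }\mathcal V,\qquad
 |G|\le\vartheta e^\Phi\ \text{ on }\mathcal V\setminus D(r,\rho),\\
 |G(1,z)|\le\vartheta e^{\Phi(1,|z|)}\ \text{ outside }D(r,\rho).
 \end{gathered}
 \label{eq:peaked}
\end{equation}
Then there is a real form $F$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|c_k(F)-c_k(G)|\le\vartheta M_k$ and $|c'_j(F)|\le n^CM'_j$ for all $k$ and
$j$;
\item $|c'_j(F)|\le\vartheta M'_j$ if the circle $|w|=r'_j$ misses $D(r,2\rho)$;
\item $|c'_j(F)-c'_j(G)|\le\vartheta M'_j$ if that circle lies in $\mathcal V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose orthonormal coordinates on $\CC^2$ whose affine coordinate $t$ vanishes at
$r$. Let $\chi$ be a fixed smooth cutoff, equal to $1$ on $D(r,\rho)$ and supported
in $D(r,2\rho)$. The weight $\Phi$ is subharmonic in $t$. H\"ormander's
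theorem~\cite[Theorem~4.4.2]{Hor90} therefore gives a solution of
$\bar\partial u=G\,\bar\partial\chi$ with
\[
 \int_\CC\frac{|u|^2e^{-2\Phi}}{(1+|t|^2)^2}
 \le\int_\CC|G\,\bar\partial\chi|^2e^{-2\Phi}\le C\vartheta^2.
\]
The function $F=\chi G-u$ is entire. Since $\Phi-N\log|t|$ is bounded at infinity,
convergence of the left integral makes $F$ a polynomial of degree at most $N$.

On a disk of radius $1/N$ in the chart $t$ or $1/t$, the weight $\Phi$ varies by
$O(1)$. Averaging the Cauchy--Pompeiu formula over such a disk bounds $|u|$ at the
center by $CN\|u\|_{L^2}+CN^{-1}\sup|\bar\partial u|$. Thus
$|F-\chi G|\le\vartheta e^\Phi$ everywhere, and (i)--(iii) follow from Cauchy's
estimate. Finally, replace the coefficients of $F$ by their real parts.
\end{proof}

To produce forms satisfying~\eqref{eq:peaked}, we multiply by
\[
 \pi_r(X,Y)=\frac{(X+QrY)^m}{(1+Qr^2)^{m/2}},\qquad \pi_\infty=Q^{m/2}Y^m.
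\]
By Cauchy--Schwarz, $|\pi_r|\le\|\cdot\|^m$ with equality at $z=r$, and
$|\pi_r|\le e^{-cm}\|\cdot\|^m$ outside $D(r,\rho/2)$. If $L$
satisfies~\eqref{eq:model}, then $|L(z)|\le n^Ce^{nU(|z|)}$ for all $z$. Hence
$L\pi_r$ satisfies~\eqref{eq:peaked}.

Two facts control the coefficients of $L\pi_r$. First, the terms of $\pi_r(1,r)$
are proportional to a binomial distribution with mean
\[
 m_r=\frac{mQr^2}{1+Qr^2}=r\frac d{dr}\,m\log\|(1,r)\|.
\]
Its mode $i_r$ satisfies $|i_r-m_r|<1$, and the term of index $i_r$ is at least
$\|(1,r)\|^m/(m+1)$. Second, fix $\eta>0$. If $\eta\le r\le n^2$, $y$ is a slope at
$r$, and $|i-ny|<1$, then
\begin{equation}
 \mu_ir^i\ge n^{-C}e^{nU(r)}.
 \label{eq:rounding}
\end{equation}
To see this, put $\mathcal E(y)=\inf_t(U(t)-y\log t)$. The logarithm of
$\mu_ir^ie^{-nU(r)}$ is
\[
 n\bigl(\mathcal E(i/n)-\mathcal E(y)\bigr)+(i-ny)\log r.
\]
The slope $y$ is bounded away from $0$. In that range
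$|\mathcal E'(y)|\le C+\log\frac1{1-y}$, by Proposition~\ref{prop:edge}(d) or by
flatness. So both terms are $O(\log n)$.

\subsection{The two test forms}

\begin{proposition}
\label{prop:bulk}
Fix $\eta>0$ and then a sufficiently small $\rho>0$. For every $k$ with
$r_k\ge\eta$, there is a real form $F$ with
\[
 c_k(F)\ge n^{-C}M_k,\qquad c_l(F)\ge-\vartheta M_l,\qquad|c'_j(F)|\le n^CM'_j
 \quad\text{for all }l,j.
\]
Moreover, $|c'_j(F)|\le\vartheta M'_j$ if the circle $|w|=r'_j$ misses
$D(r_k,2\rho)$. The same holds with the two coordinate systems exchanged.
\end{proposition}

\begin{proof}
Cover $[\eta,\infty]$ by finitely many neighborhoods from Lemma~\ref{lem:models},
and put $r=r_k$. For small $\rho$, one of them contains $D(r,2\rho)$. Let $L$ be
its model, and apply Lemma~\ref{lem:patching} to $G=L\pi_r$. The coefficients
$c_l(G)$ are nonnegative, so it remains to show that $c_k(G)\ge n^{-C}M_k$.

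For $k=N$ this is the inequality $l_n\ge n^{-C}\mu_n$. Otherwise $r\le CN$
by~\eqref{eq:rk}, and the definition of $r_k$ gives $k=ny+m_r$ for a slope $y$ at
$r$. Put $i=k-i_r$. Then $|i-ny|<1$, and~\eqref{eq:rounding} gives
\[
 c_k(G)r^k\ge l_ir^i\,\frac{\|(1,r)\|^m}{m+1}\ge n^{-C}e^{\Phi(1,r)}
 =n^{-C}M_kr^k.
\]
The last assertion is the same statement at rate $1-R$.
\end{proof}

\begin{proposition}
\label{prop:edge-form}
There is $\eta\in(0,1)$ with the following property. Let
$P'(1)/P(1)+m+1\le d\le N$. For every $j$ with $r'_j\le\eta$, there is a real form
$F$ with
\[
 c'_j(F)\ge n^{-C}M'_j,\qquad c'_l(F)\ge-\vartheta M'_l\ \text{ for all }l,\qquad
 c_k(F)\le\vartheta M_k\ \text{ for }k=0\text{ and }k\ge d.
\]
\end{proposition}

\begin{proof}
Choose $\rho$ so small that $P$ satisfies~\eqref{eq:model} on $D(1,4\rho)$, and
then $\eta$ so that $\omega([0,\eta])\subset D(1,\rho)$. Put $s=r'_j$ and
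$r=\omega(s)\le1$. Write
\[
 P\pi_r=\sum_k\gamma_kz^k,\qquad
 G=\Bigl(d-z\frac d{dz}\Bigr)(P\pi_r)=\sum_k(d-k)\gamma_kz^k.
\]
The $\gamma_k$ are nonnegative and vanish unless $0<k\le(\delta+2\epsilon)N$.
Cauchy's estimate on disks of radius $1/N$ in $\log z$ shows that $G$
satisfies~\eqref{eq:peaked} with $\mathcal V=D(1,3\rho)$. Let $F$ be the form given
by Lemma~\ref{lem:patching}. The bound on $c_k(F)$ follows from (i).

\emph{Signs.}
If the circle $|w|=r'_l$ misses $D(r,2\rho)$, then (ii) applies. Otherwise it lies
in $\mathcal V$, so (iii) applies, and $l\le C\rho N$ by~\eqref{eq:rk}. Apply
Lemma~\ref{lem:powers} to
\[
 h(u)=(1-y)\log(1+Qu)+y\log(1-u),\qquad0\le y\le\delta+3\epsilon,
\]
for which $h'(0)=Q-qy\ge c$. For small $\rho$ and $k\le(\delta+2\epsilon)N$, it
gives
\[
 K_l^{(N)}(k)>0,\qquad K_l^{(N)}(k)-K_l^{(N)}(k+1)=qK_{l-1}^{(N-1)}(k)\ge0.
\]
Thus $d-k$ and $K^{(N)}_l(k)$ are both nonincreasing in $k$. The mean of $d-k$ with
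respect to the weights $\gamma_k$ is at least $1$. By~\eqref{eq:coordinates} and
Chebyshev's sum inequality,
\begin{equation}
 c'_l(G)=q^{-RN}\sum_k(d-k)\gamma_kK_l^{(N)}(k)
 \ge q^{-RN}\sum_k\gamma_kK_l^{(N)}(k)\ge0.
 \label{eq:Chebyshev}
\end{equation}

\emph{The $j$th coefficient.}
If $j=0$, then $r=1$, and~\eqref{eq:Chebyshev} gives $c'_0(G)\ge P(1)M'_0$. Now let
$j\ge1$. Then $r<1$, and for small $\rho$ the slope $y$ at $r$ lies in
$(\delta-\epsilon/2,\delta)$. Put $k^*=ny+m_r$ and $k=\lfloor ny\rfloor+i_r$, so
that $|k-k^*|<2$. Lemma~\ref{lem:P} and~\eqref{eq:rounding} give
$\gamma_kr^k\ge n^{-C}e^{\Phi(1,r)}$.

On the real projective line, both $e^\Phi/(X^{N-k^*}Y^{k^*})$ and
$e^\Phi/(X'^{\,N-j}Y'^{\,j})$ are stationary at the point $z=r$, $w=s$. So is their
ratio, which is a constant multiple of $(1+Qw)^{N-k^*}(1-w)^{k^*}w^{-j}$. For small
$\rho$ we have $s\le t_0$, so $s$ minimizes this function on the interval $(0,t_0]$
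of Lemma~\ref{lem:powers}. Replacing $k^*$ by $k$ changes it by a bounded factor.
That lemma now gives
\[
 K_j^{(N)}(k)\,s^j\ge n^{-C}(1+Qs)^Nr^k.
\]
Keeping only this term in~\eqref{eq:Chebyshev}, we obtain
\[
 c'_j(G)s^j\ge n^{-C}\bigl(q^{-R}(1+Qs)\bigr)^Ne^{\Phi(1,r)}=n^{-C}M'_js^j.
\]
Part (iii) of Lemma~\ref{lem:patching} transfers this bound to $F$.
\end{proof}

\section{The upper bound}
\label{sec:upper}

Let $d$ be the least even integer with $d\ge P'(1)/P(1)+m+1$. By
Lemma~\ref{lem:P}, $d=d_n^*+O(\log n)$.

\begin{theorem}[upper bound]
\label{thm:upper}
For this $d$, we have $\LP_N(d)\le q^{RN}n^{O(1)}$.
\end{theorem}

\begin{proof}
Take an optimal solution $(A_k)$ of length $N$. If $q=2$, choose it to be supported
on even weights, as Lemma~\ref{lem:operations} allows. Define a linear functional
$\Lambda$ on forms by $\lambda_k=\Lambda(X^{N-k}Y^k)=A_k/v_k$. Then
\[
 \lambda'_j=\Lambda(X'^{\,N-j}Y'^{\,j})
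 =\frac{q^{(R-1)N}}{v_j}\sum_kA_kK_j^{(N)}(k)\ge0,
\]
and every form satisfies
\begin{equation}
 c_0(F)+\sum_{k\ge d}c_k(F)\lambda_k=\sum_jc'_j(F)\lambda'_j.
 \label{eq:MacWilliams}
\end{equation}
Put
\[
 H=\max_{k\ge d}M_k\lambda_k,\qquad H'=\max_jM'_j\lambda'_j.
\]
Since $d>\delta n+m$, we have $r_k\ge1$ for all $k\ge d$. Insert
in~\eqref{eq:MacWilliams} the form of Proposition~\ref{prop:bulk} for an index
attaining $H$. This gives $n^{-C}H-\vartheta(H+M_0)\le n^CH'$, and hence
\begin{equation}
 H\le n^C(H'+M_0).
 \label{eq:H}
\end{equation}

Now let $j$ attain $H'$. If $q=2$, the map $Y\mapsto-Y$ exchanges $X'$ with $Y'$ and
preserves $\Lambda$ and $\Phi$, so we may assume that $r'_j\le1$. We claim that
\begin{equation}
 n^{-C}H'-\vartheta H'\le n^CM_0+\vartheta H.
 \label{eq:Hprime}
\end{equation}
Take $\eta$ from Proposition~\ref{prop:edge-form}. If $r'_j\le\eta$, insert the form
of that proposition in~\eqref{eq:MacWilliams}. If $r'_j>\eta$, then
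$z=\omega(r'_j)$ lies in $[-1/Q,\omega(\eta)]$ for $q\ge3$ and in $[0,\omega(\eta)]$
for $q=2$. These are compact subsets of the open unit disk. A disk of small fixed
radius about this point therefore misses all the circles $|z|=r_k$ with $k\ge d$.
Proposition~\ref{prop:bulk}, with the coordinates exchanged, again
gives~\eqref{eq:Hprime}.

Equations~\eqref{eq:H} and~\eqref{eq:Hprime} imply
$M'_0\lambda'_0\le H'\le n^CM_0$. By Proposition~\ref{prop:edge}(a),
\[
 M_0=q^{(R-1)n},\qquad M'_0\lambda'_0=q^{m/2-N}\sum_kA_k.
\]
Since $m=O(\log n)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a large length $n_1$, apply Theorem~\ref{thm:upper} with
$n=n_1-\lceil B'\log n_1\rceil$, and put $t=n_1-N$. If $B'$ is large enough,
Lemma~\ref{lem:operations} gives
\[
 \LP_{n_1}(d+t)\le\LP_N(d)\le q^{RN}n^{O(1)}<q^{Rn_1}.
\]
Hence $d_q(n_1,R)\le d^*_{n_1}+O(\log n_1)$. With Corollary~\ref{cor:lower}, this
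proves~\eqref{eq:main}.

Suppose that $d=d_q(n,R)+O(\log n)$. Since $\delta>0$, there is $t=O(\log n)$ with
$d_q(n-t,R)<d\le d_q(n+t,R)$. Lemma~\ref{lem:operations} then gives
$q^{-t}q^{R(n+t)}\le\LP_n(d)\le q^tq^{R(n-t)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
The obstacles are affine in $R$, so $U_R$ is concave in $R$ and $\delta_q$ is
convex. Puncturing gives $\LP_n(d)\le q^{n-d+1}$, so $0<\delta_q(R)\le1-R$. A convex
function with these bounds is continuous and strictly decreasing. The
Gilbert--Varshamov bound and Proposition~\ref{prop:edge}(c) show that
$\delta_q(R)\to1-1/q$ as $R\to0$. The limit now follows from~\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
Take $q=2$ and $R=1/2$. Given $u$ as in the definition of $A^{\mathrm K}_\pm(n)$,
let $F$ be the negative multiple of $\sum_iv_iu_iz^i$ whose coefficients have
absolute sum $1$. The eigenvector equation reads
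$F(z)=\pm2^{-n/2}(1+z)^nF(\omega(z))$. It gives $F(1)=0$ and
$|F|\le e^{n\psi_1}$. Also $|F|\le e^{n\psi_0}$, so Theorem~\ref{thm:uncertainty}
proves the lower bound.

For the upper bound we use two results of Salmon. If $d<n/2$ and
$\LP_n(d)<2^{n/2}$, then $A^{\mathrm K}_-(n)\le d$~\cite[Lemma~3.7]{Sal26a}. Also
$A^{\mathrm K}_+(n)\le A^{\mathrm K}_-(n)$~\cite[Proposition~3.6]{Sal26a}. Apply
these with $d=d_2(n,1/2)+1$. The values of $\delta_2(1/2)$ and $\beta_2(1/2)$ are
computed in the next section.
\end{proof}

\section{Evaluation of the constants}
\label{sec:constants}

At $R=1/2$, the subharmonic function
\begin{equation}
 \frac12\log\frac{1+Q|z|^2}q=\frac12\log\frac{|1+Qz|^2+Q|1-z|^2}{q^2}
 \label{eq:barrier}
\end{equation}
equals $\psi_0$ on $\Gamma_0$ and $\psi_1$ on $\Gamma_1$. It therefore lies below
$U_{1/2}$. Since $U_R$ increases with $R$, we have $S_0=\Gamma_0$ for $R\ge1/2$.
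By~\eqref{eq:duality}, $S_1=\Gamma_1$ for $R\le1/2$.

\subsection{The half rate and the affine range}

At $R=1/2$ the obstacle problem thus becomes a Dirichlet problem on
$\Omega=\{|z|<1,\ |w|<1\}$. For $q=2$ this is the half-disk problem
of~\cite{Sal26a}. The parametrization below is familiar from Baxter's treatment of
the self-dual Potts model~\cite[Chapter~12]{Bax82}. Define a number $\tau$ and a
measure $\nu$ on $[0,\infty)$ as follows.
\begin{itemize}
\item If $q=4\cos^2\gamma<4$ with $0<\gamma<\pi/2$, then $\tau=\tan\gamma$ and
$d\nu=\dfrac{\sinh((\pi-3\gamma)t)}{\sinh(\pi t)\cosh(\gamma t)}\,dt$.
\item If $q=4$, then $\tau=1$ and $d\nu=e^{-3t}\,dt/\cosh t$.
\item If $q=4\cosh^2\gamma>4$ with $\gamma>0$, then $\tau=\tanh\gamma$. The measure
$\nu$ has mass $e^{-3\gamma t}/\cosh(\gamma t)$ at each $t=1,2,\dots$ and mass
$\frac12-\frac{(2R-1)\log q}{4\gamma}$ at $t=0$.
\end{itemize}

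\begin{proposition}
\label{prop:half}
At $R=1/2$,
\begin{equation}
 \delta_q(R)=\tau\int d\nu,\qquad
 \beta_q(R)=\frac4q\,\delta_q(R)-2\tau^3\int t^2\,d\nu.
 \label{eq:explicit}
\end{equation}
For $q\ge5$ these formulas hold on an interval about $1/2$. That interval contains
every $R$ for which $\tau\int d\nu\le1-4/q$ holds at both $R$ and $1-R$.
\end{proposition}

\begin{proof}
In the three cases, let $\mathsf s(\xi)$ be $\sin\xi$, $\xi$, and $\sinh\xi$, and
put $\gamma=1$ when $q=4$. Substitute
\[
 z=\frac{\mathsf s(\gamma-\xi)}{\mathsf s(\gamma+\xi)},\qquad
 w=\frac{\mathsf s(\xi)}{\mathsf s(2\gamma-\xi)},\qquad
 1-z=\frac{\sqrt q\,\mathsf s(\xi)}{\mathsf s(\gamma+\xi)}.
\]
Then $\Omega$ becomes the strip $0<\re\xi<\gamma$, taken modulo $\pi\iu$ when
$q\ge5$. The boundary values are $0$ on $\re\xi=0$ and
$(R-\frac12)\log q+\log|\mathsf s(\xi)/\mathsf s(\gamma+\xi)|$ on $\re\xi=\gamma$.
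The bounded harmonic function with these values is the real part of
\begin{equation}
 g=-\int\frac{\sinh(2t\xi)}t\,d\nu(t).
 \label{eq:g-explicit}
\end{equation}
To check the values on $\re\xi=\gamma$, integrate
$\partial_a\log|\mathsf s(a+\iu y)|$ over $\gamma\le a\le2\gamma$. In the three
cases this derivative equals
\[
 2\int_0^\infty\frac{\sinh((\pi-2a)t)}{\sinh(\pi t)}\cos(2ty)\,dt,\quad
 2\int_0^\infty e^{-2at}\cos(2ty)\,dt,\quad
 1+2\sum_{t\ge1}e^{-2at}\cos(2ty).
\]
For $z=e^{-p}$ we have $\xi=\frac\tau2\bigl(p-p^3/(3q)+O(p^5)\bigr)$. Substitution
in~\eqref{eq:g-explicit} gives~\eqref{eq:explicit}.

Now let $q\ge5$, so that $\Omega$ is an annulus. Extend $\re g$ by $\psi_0$ on
$|z|\ge1$ and by $\psi_1$ on $|w|\ge1$. If the extension is subharmonic, it equals
$U_R$ by the maximum principle. By~\eqref{eq:duality}, it is subharmonic exactly
when $-dg/dp\le1$ on the imaginary axis at both rates $R$ and $1-R$. These
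inequalities are affine in $R$, so they define an interval. At $R=1/2$, comparison
with~\eqref{eq:barrier} gives $-dg/dp\le Q/q<1$, so $1/2$ is an interior point.
Finally, on the imaginary axis $0<d\xi/dp\le1/(2\tau)$ and
$-dg/d\xi\le2\int d\nu$. The condition $\tau\int d\nu\le\tau^2=1-4/q$ is therefore
sufficient.
\end{proof}

For large $q$, the last condition holds when $\min(R,1-R)\ge(2+o(1))/q$. For
$q=2,3,4$, the density of $\nu$ at $t=x/\gamma$ is, respectively,
\[
 \frac14\Bigl(\frac2{\cosh2x}-\frac1{\cosh^2x}\Bigr),\qquad
 \frac16\Bigl(\frac4{2\cosh2x-1}-\frac1{\cosh^2x}\Bigr),\qquad
 2\sum_{k\ge2}(-1)^ke^{-2kx}.
\]
The table in the introduction follows by termwise integration, using
\[
 \int_0^\infty\frac{dy}{\cosh y+\cos a}=\frac a{\sin a},\qquad
 \int_0^\infty\frac{y^2\,dy}{\cosh y+\cos a}=\frac{a(\pi^2-a^2)}{3\sin a}.
\]

\subsection{Binary codes at every rate}

\begin{proposition}
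\label{prop:binary}
For $k>0$ put $\Delta_k(\phi)=\sqrt{\max(0,1-k^2\sin^2\phi)}$. For each $R$ there is
a unique $k$ with
\[
 \delta_2(R)=\frac12-\frac1\pi\int_0^{\pi/2}\Delta_k(\phi)\,d\phi,
 \qquad\text{and then}\qquad
 \beta_2(R)=\frac{2k^2}\pi\int_0^{\pi/2}\cos(2\phi)\,\Delta_k(\phi)\,d\phi.
\]
\end{proposition}

The first formula is the parametrization of~\cite{Sal26b}, with elliptic modulus
$\min(k,1/k)$. That paper also gives $R$ in closed form in terms of the modulus.

\begin{proof}
Here $U(-\bar z)=U(z)$ and $U(1/\bar z)=U(z)-\log|z|$. The function $g'$ is bounded
on the right half-disk, and $u=1+2\re g'=1-2r\partial_rU$ is harmonic there. On the
part of the semicircle in $S_0$ we have $\partial_\theta U=0$, so $g'$ is real. By
symmetry the same holds on the part of the diameter outside $S_1$. On the rest of
the semicircle, symmetry gives $u=0$. At the points $\iu y$ of the rest of the
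diameter, $u=(1-y^2)/(1+y^2)$.

The map $v=\sinh p$ takes the half-disk to the right half-plane and the semicircle to
$[-\iu,\iu]$. By Lemma~\ref{lem:monotone} at rates $R$ and $1-R$, the contact sets
meet the semicircle in an arc about $1$ and the diameter in a segment about $0$. At
least one of them is full. Hence, apart from finitely many points and for some
$k>0$, the function $g'$ is real on the boundary where $|v|<1/k$, and
$u=\sqrt{\max(0,1-|v|^{-2})}$ where $|v|>1/k$. Reflection extends $u$ to a bounded
harmonic function of $1/v$ outside the segment $[-\iu k,\iu k]$. For real $v$, the
Poisson formula for this domain reads
\[
 u=\frac2\pi\int_0^{\pi/2}\frac{\sqrt{1+k^2v^2}}{1+k^2v^2\sin^2\phi}\,
 \Delta_k(\phi)\,d\phi.
\]
Comparing with $u=1-2\delta+\beta v^2/2+O(v^4)$ gives both formulas. The first
determines $k$, because $\int\Delta_k$ is strictly decreasing in $k$.
\end{proof}

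\end{document}
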